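\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[all,cmtip]{xy}
\usepackage[hidelinks]{hyperref}

\title{Glider representations and the undecidability of wild algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\newcommand{\Glid}{\operatorname{Glid}}
\newcommand{\Preglid}{\operatorname{Preglid}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sV}{\mathsf{V}}
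\newcommand{\sU}{\mathsf{U}}

\begin{document}

\begin{abstract}
Prest conjectured that the first-order theory of modules over a finite-dimensional algebra of wild representation type is undecidable. This was known for finitely controlled wild algebras. We prove it for every wild algebra over an infinite field, and we show that the theory of the finite-dimensional modules is undecidable as well.

Given a wild algebra $A$ and a finitely presented algebra $B$, we construct an exact functor from $B$-modules to $A$-modules, and an interpretation functor in the opposite direction, whose composition is $X \mapsto X^m$ for some $m \geq 1$. The proof stores a $B$-module as a glider representation (in the sense of Henrard and van Roosmalen) inside a nilpotent $k[x_1,x_2]$-module. Near a general point of the plane, a representation embedding lets us recover this module up to a unipotent twist. The twist changes the module, but it only replaces the glider by a direct sum of copies of itself.
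\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Wild algebras appear throughout representation theory, and their modules are regarded as unclassifiable because they encode arbitrary pairs of linear operators (see, for example, \cite{CrawleyBoevey88, Drozd80}). In the following example, the encoding can be undone by first-order formulas. Let $A = k[z_0,z_1,z_2]/(z_0,z_1,z_2)^2$. If $x_1$ and $x_2$ are operators on a vector space $X$, then $N = X \oplus X$ is an $A$-module via
\[z_0(\xi,\xi') = (0,\xi), \qquad z_1(\xi,\xi') = (0,x_1\xi), \qquad z_2(\xi,\xi') = (0,x_2\xi).\]
We find $X$ back as the subspace $z_0N$, and the equation $x_iv = v'$ as the formula $\exists u\,(z_0u = v \wedge z_iu = v')$. Every first-order question about two operators is thus a question about $A$-modules. Since two operators suffice to express the word problem for groups, the theory of $A$-modules is undecidable. Arguments of this kind go back to Baur \cite{Baur75} and to Kokorin and Mart'yanov \cite{KokorinMartyanov73}.

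Prest conjectured that the same conclusion holds for every wild algebra (see \cite[chapter 17]{Prest88}). This is one half of the expected equivalence between tameness and decidability. He proved it for strictly wild algebras \cite{Prest96a}, and Gregory and Prest extended it to finitely controlled wild algebras \cite{GregoryPrest16}. To the best of our knowledge, the general case has remained open.

The difficulty is that wildness only provides the encoding. It gives a functor $F$ into $\Mod A$ which distinguishes isomorphism classes, but it does not describe the morphisms $F(X) \to F(Y)$. Any construction by formulas has to be compatible with all of these morphisms, and both earlier results assume that they have a particular form. We need no assumption of this kind.

\begin{theorem}\label{theorem:IntroUndecidable}
Let $A$ be a wild finite-dimensional algebra over an infinite field. The theory of all $A$-modules and the theory of all finite-dimensional $A$-modules are both undecidable.
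\end{theorem}

We deduce this from the following statement (see theorems \ref{theorem:Interpretation} and \ref{theorem:Undecidable}).

\begin{theorem}\label{theorem:IntroInterpretation}
Let $A$ be as above. There is an integer $m \geq 1$ such that, for every finitely presented algebra $B$, there exist
\begin{enumerate}
\item a finitely axiomatizable definable subcategory $\DD \subseteq \Mod A$,
\item an exact functor $G\colon \Mod B \to \Mod A$ with values in $\DD$, and
\item an interpretation functor $I\colon \DD \to \Mod B$,
\end{enumerate}
together with a natural isomorphism $IG(X) \cong X^m$. Both functors preserve finite-dimensionality.
\end{theorem}

As $X$ and $X^m$ are elementarily equivalent, the theory of $A$-modules faithfully interprets the theory of $B$-modules (corollary \ref{corollary:Faithful}).

The proof uses the language of, and has a parallel in, the work of Henrard and van Roosmalen on glider representations \cite{HenrardVanRoosmalen20}. They retain a filtration at a chosen set of degrees, and they treat the module in which it is realized as auxiliary: a change of this module which preserves the retained data becomes invertible. They also show that a very short filtration can suffice to reconstruct an algebra. In the same way, we do not try to recover the module $X$ from $F(X)$. We only recover a glider which has been stored in $X$.

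Let us sketch the construction. We restrict $F$ to modules over $R = k[x_1,x_2]$ and write $L$ for its left adjoint. The composition $LF$ is the tensor product with a coherent sheaf on $\mathbb{A}^2 \times \mathbb{A}^2$. We show that this sheaf has a nonzero subsheaf $C$ supported on the diagonal. If $X$ is a nilpotent module at a general point, then $C \otimes_R X$ is exactly the part of $LF(X)$ supported at that point. It is therefore preserved by all morphisms of $A$-modules, and it is the value on $F(X)$ of a functor $T$ given by formulas.

The left and right actions of $R$ on $C$ differ by nilpotent operators, so $C \otimes_R X$ need not be a sum of copies of $X$. However, the discrepancy moves degrees by a bounded amount. We therefore place a $\bZ^2$-indexed glider in $X$ at degrees which are further apart than this bound (the functor $\rho$), and we read it off with a matching tolerance (the functor $\gamma$). Figure \ref{figure:Overview} collects the functors involved. The square and the triangle commute up to natural isomorphism.

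\begin{figure}[htbp]
\[\xymatrix@C=3.5em{
{\Mod B} \ar[r]^-{\sigma} & {\Glid_n} \ar[r]^-{\rho} \ar[d]_{(-)^m} & {\Mod R/\mm^d} \ar[r]^-{F} \ar[d]_{C \otimes_R -} & {\Mod A} \ar[dl]^{T} \\
& {\Preglid} & {\Mod R} \ar[l]^-{\gamma} &
}\]
\caption{Storing and recovering a glider}
\label{figure:Overview}
\end{figure}

\subsection*{Structure of the paper}

In \S\ref{section:Preliminaries} we fix terminology and list the standard results that we use.

In \S\ref{section:Gliders} we define $\rho$ and $\gamma$, and we prove that the square in figure \ref{figure:Overview} commutes. The algebra $A$ plays no role there.

In \S\ref{section:Families} we construct the bimodule $C$ and the functor $T$, and we prove that the triangle commutes.

In \S\ref{section:Undecidability} we combine both parts to obtain theorems \ref{theorem:IntroUndecidable} and \ref{theorem:IntroInterpretation}. The appendix relates our results to the literature and says what is left open.

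\section{Preliminaries}\label{section:Preliminaries}

We fix an infinite field $k$. Algebras are unital $k$-algebras, modules are left modules unless stated otherwise, and $k$ acts centrally on bimodules. We write $R = k[x_1,x_2]$ and $\mm = (x_1,x_2)$.

\subsection{Wild algebras and separating families}

\begin{definition}
A finite-dimensional algebra $A$ is \emph{wild} if there is an $A$-$k\langle x_1,x_2\rangle$-bimodule $M'$, free of finite rank over $k\langle x_1,x_2\rangle$, such that the functor $M' \otimes_{k\langle x_1,x_2\rangle} -$ on finite-dimensional modules preserves indecomposability and sends nonisomorphic modules to nonisomorphic modules.
\end{definition}

By the Krull--Schmidt theorem, it is equivalent to impose the last condition on indecomposable modules only. We will use less than wildness.

\begin{definition}\label{definition:Separating}
Let $A$ be a finitely generated algebra. A \emph{separating family} over $A$ is an $A$-$R$-bimodule $M$, free of finite rank over $R$, such that $M \otimes_R X \cong M \otimes_R Y$ implies $X \cong Y$ for all finite-dimensional $R$-modules $X$ and $Y$.
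\end{definition}

\begin{remark}\label{remark:WildSeparating}
Every wild algebra has a separating family, namely $M' \otimes_{k\langle x_1,x_2\rangle} R$.
\end{remark}

\subsection{Coherent functors and interpretations}\label{subsection:Interpretations}

Our references for this subsection are \cite{Prest88, Prest09}. The language of $A$-modules has the symbols $+$ and $0$, and a unary function symbol for each element of $A$. A \emph{pp formula} is an existentially quantified finite system of homogeneous linear equations. A \emph{pp-pair} $\varphi/\psi$ consists of pp formulas with $\psi(N) \subseteq \varphi(N)$ for every module $N$. A functor $\Mod A \to \Mod k$ is \emph{coherent} if it is isomorphic to $N \mapsto \varphi(N)/\psi(N)$ for some pp-pair. The following facts can be found in \cite[\S10.2]{Prest09}.

\begin{proposition}\label{proposition:Coherent}
\begin{enumerate}
\item If $N_0$ is a finitely presented left module and $P$ is a finitely presented right module, then $\Hom_A(N_0,-)$ and $P \otimes_A -$ are coherent.
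\item Coherent functors are closed under finite direct sums, and under kernels, images and cokernels of natural transformations.
\item Every natural transformation between coherent functors is defined by a pp formula.
\end{enumerate}
\end{proposition}

Note that a finite-dimensional module over a finitely generated algebra is finitely presented.

\begin{definition}
A \emph{finitely axiomatizable definable subcategory} $\DD \subseteq \Mod A$ is the full subcategory of modules on which finitely many given pp-pairs vanish.

Let $B$ be an algebra with generators $b_1, \ldots, b_\ell$. An \emph{interpretation functor} $I\colon \DD \to \Mod B$ is a functor of the form $I(N) = \varphi(N)/\psi(N)$, for a pp-pair $\varphi/\psi$, such that the action of each $b_j$ is defined by a pp formula which does not depend on $N \in \DD$.
\end{definition}

By substituting the defining formulas, one translates each sentence $\chi$ about $B$-modules into a sentence $\chi^I$ about $A$-modules. For $N \in \DD$, we have $N \models \chi^I$ if and only if $I(N) \models \chi$.

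\begin{remark}\label{remark:BaurMonk}
By the Baur--Monk theorem (see \cite[chapter 2]{Prest88}), two modules are elementarily equivalent if, for every pp-pair, the groups $\varphi/\psi$ are either both infinite or of the same finite order. These groups are vector spaces over the infinite field $k$. Hence, $X$ and $X^m$ are elementarily equivalent for all $m \geq 1$.
\end{remark}

\subsection{Pregliders and gliders}

Let $S$ be a ring filtered by an ordered group $\Gamma$, and let $\Lambda \subseteq \Gamma$. In \cite{HenrardVanRoosmalen20}, a \emph{preglider} is an $S$-module $V$ with subgroups $(V_\lambda)_{\lambda \in \Lambda}$ such that, for $\mu \leq \lambda$, the filtered piece of $S$ of degree $\lambda\mu^{-1}$ maps $V_\mu$ into $V_\lambda$. The category of \emph{gliders} arises by inverting the morphisms which are bijective on each $V_\lambda$.

We need the case where $S = k$ is trivially filtered, $\Gamma = \bZ^2$ has the product order, and $\Lambda = \bN^2$. A preglider is then a vector space $V$ with subspaces $V_\lambda$ such that $V_\mu \subseteq V_\lambda$ whenever $\mu \leq \lambda$. We write $\Preglid$ for the category of these objects, and $|\lambda| = \lambda_1 + \lambda_2$.

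\begin{definition}
Let $n \geq 0$. We write $\Glid_n$ for the full subcategory of $\Preglid$ given by those $V$ with $V_{(0,0)} = 0$ and $V_\lambda = V$ for $|\lambda| > n$.
\end{definition}

For these objects the space $V$ is one of the $V_\lambda$, so pregliders and gliders need not be distinguished.

\subsection{Commutative algebra}

We use three standard results (see \cite[theorem 3.1, lemmas 3.3 and 5.1, theorem 14.4]{Eisenbud95}).

\begin{proposition}\label{proposition:CommutativeAlgebra}
Let $S$ be a commutative Noetherian ring, $\mathfrak{a} \subseteq S$ an ideal, and $W$ a finitely generated $S$-module.
\begin{enumerate}
\item\label{enumerate:Regular} If no nonzero element of $W$ is killed by $\mathfrak{a}$, then some $h \in \mathfrak{a}$ acts injectively on $W$.
\item\label{enumerate:ArtinRees} \emph{(Artin--Rees)} For each submodule $W' \subseteq W$, there is a $c$ such that $\mathfrak{a}^{j+c}W \cap W' \subseteq \mathfrak{a}^jW'$ for all $j \geq 0$.
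\item\label{enumerate:GenericFreeness} \emph{(Generic freeness)} If $S$ is a finitely generated $R$-algebra, then $W[f^{-1}]$ is free over $R[f^{-1}]$ for some nonzero $f \in R$.
\end{enumerate}
\end{proposition}

\section{Gliders inside nilpotent modules}\label{section:Gliders}

Fix integers $r \geq 1$ and $n \geq 0$, and put
\[q = 2r+1, \qquad d = q(n+2).\]
In this section, we store an object of $\Glid_n$ in a nilpotent $R$-module. We then show that it can be read off after the module has been twisted by a bimodule which is supported on the diagonal.

\subsection{\texorpdfstring{The functors $\rho$ and $\gamma$}{The functors rho and gamma}}

For $\alpha \in \bN^2$, we write $x^\alpha = x_1^{\alpha_1}x_2^{\alpha_2}$.

\begin{definition}
\begin{enumerate}
\item The functor $\rho\colon \Glid_n \to \Mod R$ is given by
\[\rho(V) = (R \otimes_k V) \Big/ \sum_{\mu \in \bN^2} x^{q\mu}R \otimes_k V_\mu.\]
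\item The functor $\gamma\colon \Mod R \to \Preglid$ sends $Z$ to the space $Z/\mm Z$, where $\gamma(Z)_\lambda$ is the image of
\[\{z \in Z \mid x^{q\lambda + (r,r)}z = 0\}.\]
\end{enumerate}
\end{definition}

\begin{remark}\label{remark:RhoGraded}
As a vector space, $\rho(V) = \bigoplus_{\alpha \in \bN^2} x^\alpha \otimes V/V_{\lfloor \alpha/q \rfloor}$, where the integer part is taken in each coordinate. If $|\alpha| \geq d$, then $|\lfloor \alpha/q \rfloor| > n$. Hence, $\mm^d\rho(V) = 0$.
\end{remark}

\subsection{Twisting by a unipotent bimodule}

\begin{notation}
We view $R$-bimodules as modules over $R^e = k[x_1,x_2,y_1,y_2]$, where $x_i$ gives the left action and $y_i$ the right action. We write $J = (x_1-y_1, x_2-y_2)$ for the ideal of the diagonal. On a bimodule, $\mm$ always acts from the left.
\end{notation}

\begin{lemma}\label{lemma:Sandwich}
Let $C$ be an $R$-bimodule with $J^rC = 0$. For all $j \geq 0$ and $\alpha \in \bN^2$, we have
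\[y_i^{j+r}C \subseteq x_i^jC \qquad \text{and} \qquad x^{\alpha+(r,r)}C \subseteq y^\alpha C.\]
\end{lemma}

\begin{proof}
Expand $y_i^{j+r} = (x_i + (y_i-x_i))^{j+r}$. Each term is divisible by $x_i^j$ or by $(y_i-x_i)^r$, and this gives the first inclusion. By symmetry, $x_i^{j+r}C \subseteq y_i^jC$. The second inclusion follows by applying this for $i=1$ and for $i=2$.
\end{proof}

\begin{theorem}\label{theorem:GliderSurvives}
Let $C$ be an $R$-bimodule which is flat as a left $R$-module and satisfies $J^rC = 0$. Write $\overline{C} = C/\mm C$. For $V \in \Glid_n$, there is a natural isomorphism
\[\gamma(C \otimes_R \rho(V)) \cong \overline{C} \otimes_k V\]
which identifies the subspace of degree $\lambda$ with $\overline{C} \otimes_k V_\lambda$.
\end{theorem}

\begin{proof}
Write $Z = C \otimes_R \rho(V)$. By right exactness,
\[Z = (C \otimes_k V)/K, \qquad \text{where } K = \sum_{\mu} y^{q\mu}C \otimes_k V_\mu.\]
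Only the terms with $\mu \neq (0,0)$ contribute, and for these lemma \ref{lemma:Sandwich} gives $y^{q\mu}C \subseteq \mm C$. Hence, $Z/\mm Z = \overline{C} \otimes_k V$, naturally in $V$.

Fix $\lambda$ and put $\alpha = q\lambda + (r,r)$. By lemma \ref{lemma:Sandwich}, we have $x^\alpha(C \otimes_k V_\lambda) \subseteq K$. This shows that $\overline{C} \otimes_k V_\lambda \subseteq \gamma(Z)_\lambda$.

For the other inclusion, let $z \in C \otimes_k V$ satisfy $x^\alpha z \in K$, and let $z'$ be its image in $W = C \otimes_k (V/V_\lambda)$. The terms of $K$ with $\mu \leq \lambda$ map to zero in $W$. If $\mu \not\leq \lambda$, then there is an $i$ with
\[q\mu_i \geq q\lambda_i + q = \alpha_i + 1 + r,\]
so that $y^{q\mu}C \subseteq x_i^{\alpha_i+1}C$. We obtain
\[x^\alpha z' \in (x_1^{\alpha_1+1}, x_2^{\alpha_2+1})W.\]
Multiplication by $x^\alpha$ is an injection $R/\mm \to R/(x_1^{\alpha_1+1}, x_2^{\alpha_2+1})$. It stays injective after tensoring with the flat left $R$-module $W$, and therefore $z' \in \mm W$. Thus, the class of $z$ in $\overline{C} \otimes_k V$ lies in $\overline{C} \otimes_k V_\lambda$.
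\end{proof}

The next example shows that the theorem has no counterpart for the module $\rho(V)$ itself.

\begin{example}\label{example:Twist}
Assume that $k$ has characteristic zero. Let $t = x_1-y_1$ and $C = R^e/(t^2, x_2-y_2)$, so that we can take $r=2$ and $q=5$. Let $V = k$ with $V_\lambda = V$ for all $\lambda \neq (0,0)$. We find $\rho(V) = R/(x_1^5,x_2^5)$ and
\[C \otimes_R \rho(V) = k[y_1,y_2,t]/(y_1^5,y_2^5,t^2).\]
Here $x_1^5$ acts as $5y_1^4t \neq 0$. Hence, $C \otimes_R \rho(V)$ is not a direct sum of copies of $\rho(V)$, although the glider it carries is $V \oplus V$.
\end{example}

\section{Separating families near a general point}\label{section:Families}

Let $A$ be a finitely generated algebra with a separating family $M$, and write $F = M \otimes_R -$. Our goal is a coherent functor which, on modules of the form $F(X)$, returns a twist of $X$ as in theorem \ref{theorem:GliderSurvives}.

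\subsection{The left adjoint}

The functor $F$ is exact. The $R$-$A$-bimodule $M^* = \Hom_R(M,R)$ is free of finite rank over $R$, and $F \cong \Hom_R(M^*,-)$. Hence, $F$ has the left adjoint $L = M^* \otimes_A -$. We have
\[LF(X) = E \otimes_R X, \qquad \text{where } E = M^* \otimes_A M.\]
As a quotient of $M^* \otimes_k M$, the $R^e$-module $E$ is finitely generated.

The following lemma is the only place where we use that $M$ is separating.

\begin{lemma}\label{lemma:NonzeroTorsion}
Let $p \in k^2$, with maximal ideal $\mm_p \subset R$ and simple module $k_p = R/\mm_p$. Then $LF(k_p)$ contains a nonzero element killed by $\mm_p$.
\end{lemma}

\begin{proof}
The $R$-module $W = LF(k_p)$ is finitely generated. Assume that it has no such element. By proposition \ref{proposition:CommutativeAlgebra}, there are an $h \in \mm_p$ acting injectively on $W$ and a $j \geq 1$ such that
\[\mm_p^jW \cap hW \subseteq h\mm_pW.\]
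The counit $\varepsilon\colon W \to k_p$ factors through a map $\bar\varepsilon\colon Y \to k_p$, where $Y = W/\mm_p^jW$ is finite-dimensional. By the triangle identity, $F(\varepsilon)$ is a split epimorphism, and hence so is $F(\bar\varepsilon)$. As $F$ is exact, we find $F(Y) \cong F(\ker\bar\varepsilon \oplus k_p)$. As $M$ is separating, it follows that $Y \cong \ker\bar\varepsilon \oplus k_p$.

In particular, $\dim \Hom_R(k_p,Y) > \dim \Hom_R(k_p,\ker\bar\varepsilon)$. So there is a $u \in W$ with $\mm_pu \subseteq \mm_p^jW$ and $\varepsilon(u) \neq 0$. We then have $hu \in \mm_p^jW \cap hW \subseteq h\mm_pW$, and thus $u \in \mm_pW$. This forces $\varepsilon(u) = 0$, a contradiction.
\end{proof}

\subsection{Choosing a general point}\label{subsection:GeneralPoint}

Let $C \subseteq E$ be the submodule of all elements killed by a power of $J$. We make three choices, using proposition \ref{proposition:CommutativeAlgebra}.

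\begin{itemize}
\item As $C$ is finitely generated, it is killed by a power of $J$. By Artin--Rees, we can choose $r \geq 1$ with $J^rE \cap C = 0$. In particular, $J^rC = 0$.
\item No nonzero element of $E/C$ is killed by $J$, so we can choose an $h \in J$ which acts injectively on $E/C$.
\item By generic freeness, we can choose a nonzero $f \in R$ such that the bimodules
\[E/C, \qquad E/(C+hE), \qquad E/(C+J^rE)\]
become free right $R[f^{-1}]$-modules after inverting $f(y_1,y_2)$, and such that $C' = C[f(x_1,x_2)^{-1}]$ is a free left $R[f^{-1}]$-module.
\end{itemize}

Since $k$ is infinite, there is a $p \in k^2$ with $f(p) \neq 0$. A translation of the coordinates on $R$ does not change the ideal $J$, so \emph{we assume from now on that $p$ is the origin}.

\begin{proposition}\label{proposition:Torsion}
Let $d \geq 1$ and let $X$ be an $R$-module, of any dimension, with $\mm^dX = 0$.
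\begin{enumerate}
\item\label{enumerate:Torsion1} The map $C \otimes_R X \to LF(X)$ is injective. Its image consists of all elements killed by a power of $\mm$.
\item\label{enumerate:Torsion2} The map $C \otimes_R X \to LF(X)/\mm^{r+d}LF(X)$ is injective.
\end{enumerate}
\end{proposition}

\begin{proof}
As $f$ acts invertibly on $X$, the choice of $f$ guarantees that the three sequences
\begin{gather*}
0 \to C \to E \to E/C \to 0,\\
0 \to E/C \xrightarrow{\;h\;} E/C \to E/(C+hE) \to 0,\\
0 \to C \to E/J^rE \to E/(C+J^rE) \to 0
\end{gather*}
remain exact after applying $- \otimes_R X$. We also note the inclusions of ideals
\[(x_1,x_2)^{r+d} \subseteq J^r + (y_1,y_2)^d \qquad \text{and} \qquad J \subseteq (x_1,x_2) + (y_1,y_2).\]

By the first sequence, $C \otimes_R X$ is a submodule of $E \otimes_R X$ with quotient $(E/C) \otimes_R X$. It is killed by $\mm^{r+d}$. Suppose that $w \in (E/C) \otimes_R X$ is killed by a power of $\mm$. As it is also killed by $(y_1,y_2)^d$, it is killed by a power of $J$, and hence by a power of $h$. The second sequence shows that $w = 0$. This proves \eqref{enumerate:Torsion1}.

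By the third sequence, $C \otimes_R X$ embeds in $(E/J^rE) \otimes_R X$. The latter is a quotient of $LF(X)$ which is killed by $\mm^{r+d}$. This proves \eqref{enumerate:Torsion2}.
\end{proof}

\begin{corollary}\label{corollary:Multiplicity}
The integer $m = \dim_k C/\mm C$ is finite and positive.
\end{corollary}

\begin{proof}
It is finite since $C/\mm C$ is a finitely generated module over the finite-dimensional algebra $R^e/(J^r + (x_1,x_2))$. By lemma \ref{lemma:NonzeroTorsion} and proposition \ref{proposition:Torsion}\eqref{enumerate:Torsion1}, the quotient $C \otimes_R R/\mm$ of $C$ is nonzero and is killed by a power of $\mm$. Hence, $C \neq \mm C$.
\end{proof}

\subsection{\texorpdfstring{The functor $T$}{The functor T}}

The module $M^*$ is infinite-dimensional, so $L$ need not be coherent. By truncating it, we obtain a coherent functor which still sees $C \otimes_R X$.

\begin{proposition}\label{proposition:T}
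For each $d \geq 1$, there is a functor $T\colon \Mod A \to \Mod R$, coherent as a functor to $\Mod k$, and a natural isomorphism $TF(X) \cong C \otimes_R X$ for $X \in \Mod R/\mm^d$.
\end{proposition}

\begin{proof}
Consider the finite-dimensional modules
\[N_0 = F(R/\mm^d), \qquad Z_0 = C \otimes_R R/\mm^d \subseteq L(N_0), \qquad P = M^*/\mm^{r+d}M^*.\]
For an $A$-module $N$, we have $P \otimes_A N = L(N)/\mm^{r+d}L(N)$. We define $T(N)$ as the image of the $R$-linear map
\[Z_0 \otimes_k \Hom_A(N_0,N) \to P \otimes_A N, \qquad z \otimes g \mapsto \overline{L(g)(z)}.\]
This map is natural in $N$, so $T$ is coherent by proposition \ref{proposition:Coherent}.

Now let $N = F(X)$ with $\mm^dX = 0$, and let $g\colon N_0 \to N$ be any morphism of $A$-modules. The map $L(g)$ is $R$-linear and $Z_0$ is killed by a power of $\mm$. By proposition \ref{proposition:Torsion}\eqref{enumerate:Torsion1}, we have
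\[L(g)(Z_0) \subseteq C \otimes_R X.\]
Conversely, for $\xi \in X$, let $u\colon R/\mm^d \to X$ be the map with $u(1) = \xi$. The morphism $g = F(u)$ satisfies $L(g)(c \otimes 1) = c \otimes \xi$ for all $c \in C$. Hence, $T(N)$ is exactly the image of $C \otimes_R X$ in $P \otimes_A N$. By proposition \ref{proposition:Torsion}\eqref{enumerate:Torsion2}, this image is naturally isomorphic to $C \otimes_R X$.
\end{proof}

\subsection{Some examples}

\begin{example}
Consider the family from the introduction. Here, $M$ has a basis $u,v$ over $R$ with $z_0u = v$ and $z_iu = vx_i$ for $i=1,2$, and with $v$ killed by $z_0$, $z_1$ and $z_2$. In terms of the dual basis, the relations of $E$ are
\[u^* \otimes v = 0, \qquad u^* \otimes u = v^* \otimes v, \qquad (x_i-y_i)(u^* \otimes u) = 0.\]
So $E \cong R^e/J \oplus R^e$, and we find $C = R^e/J$ and $m=1$. The free summand accounts for the morphisms $F(X) \to F(Y)$ that are not induced by maps of $R$-modules. It contributes the torsion-free summand $R \otimes_k X$ of $LF(X)$, which $T$ discards.
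\end{example}

\begin{example}
For a constant family $M = N \otimes_k R$, the $R^e$-module $E$ is free and $C = 0$. Thus, corollary \ref{corollary:Multiplicity} fails without a hypothesis on $M$.
\end{example}

\section{Interpretations and undecidability}\label{section:Undecidability}

Let $A$ be a finitely generated algebra with a separating family. By remark \ref{remark:WildSeparating}, everything in this section applies to wild finite-dimensional algebras. We keep the choices made in \S\ref{subsection:GeneralPoint}. In particular, $r$ and $m$ are fixed, and we use this $r$ to define $\rho$ and $\gamma$.

\subsection{Recovering gliders}

\begin{proposition}\label{proposition:RecoverGliders}
For each $n \geq 0$, there is a coherent functor $\sV$ on $\Mod A$ with coherent subfunctors $(\sV_\lambda)_{\lambda \in \bN^2}$ such that, for $V \in \Glid_n$, there is a natural isomorphism $\sV(F\rho(V)) \cong V^m$ identifying $\sV_\lambda(F\rho(V))$ with $V_\lambda^m$.
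\end{proposition}

\begin{proof}
Take $T$ as in proposition \ref{proposition:T} with $d = q(n+2)$, and put $\sV = \gamma \circ T$. Explicitly, $\sV$ is the cokernel of $(x_1,x_2)\colon T \oplus T \to T$, and $\sV_\lambda$ is the image in $\sV$ of the kernel of $x^{q\lambda+(r,r)}\colon T \to T$. These functors are coherent by proposition \ref{proposition:Coherent}.

By remark \ref{remark:RhoGraded} and proposition \ref{proposition:T}, we have $TF\rho(V) \cong C \otimes_R \rho(V)$. This module is killed by a power of $\mm$, so $f$ acts invertibly on it, and it equals $C' \otimes_R \rho(V)$. The bimodule $C'$ is flat on the left and is killed by $J^r$. Moreover, $C'/\mm C' = C/\mm C$ has dimension $m$. The result now follows from theorem \ref{theorem:GliderSurvives}.
\end{proof}

\subsection{Recovering modules}

The degrees $\lambda$ with $|\lambda| = n$ are pairwise incomparable, so the corresponding subspaces of a glider can be chosen freely. This allows for the classical encoding of operators by their graphs (see \cite{Baur75, Brenner67}).

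\begin{theorem}\label{theorem:Interpretation}
Let $B$ be a finitely presented algebra. There are a finitely axiomatizable definable subcategory $\DD \subseteq \Mod A$, an exact functor $G\colon \Mod B \to \Mod A$ with values in $\DD$, and an interpretation functor $I\colon \DD \to \Mod B$, such that $IG(X) \cong X^m$ naturally in $X$. Both $G$ and $I$ preserve finite-dimensionality.
\end{theorem}

\begin{proof}
Let $b_1, \ldots, b_\ell$ be the generators in a finite presentation of $B$, and put $n = \ell+2$. For a $B$-module $X$, we define $\sigma(X) \in \Glid_n$ as follows. The underlying space is $V = X \oplus X$. We put $V_\lambda = 0$ for $|\lambda| < n$ and $V_\lambda = V$ for $|\lambda| > n$. The subspaces $U_i = V_{(i,n-i)}$ are
\[U_0 = X \oplus 0, \qquad U_1 = 0 \oplus X, \qquad U_2 = \{(\xi,\xi) \mid \xi \in X\}, \qquad U_{2+j} = \{(\xi,b_j\xi) \mid \xi \in X\}.\]
Let $G = F \circ \rho \circ \sigma$. Each quotient $V/V_\lambda$ is naturally isomorphic to $X^2$, $X$ or $0$. By remark \ref{remark:RhoGraded}, the vector space $G(X)$ is naturally a finite direct sum of copies of $X$. Hence, $G$ is exact and preserves finite-dimensionality.

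With the functors from proposition \ref{proposition:RecoverGliders}, write $\sU_i = \sV_{(i,n-i)}$. Let $\DD_0$ be the category of all $A$-modules $N$ for which
\[\sV(N) = \sU_i(N) \oplus \sU_1(N) \quad (0 \leq i \leq n,\ i \neq 1) \qquad \text{and} \qquad \sV(N) = \sU_0(N) \oplus \sU_2(N).\]
These conditions express the vanishing of finitely many coherent functors.

Let $N \in \DD_0$ and $v \in \sU_0(N)$. There is a unique $u \in \sU_1(N)$ with $v+u \in \sU_{2+j}(N)$, and then a unique $v' \in \sU_0(N)$ with $v'+u \in \sU_2(N)$. The assignment $v \mapsto v'$ is a linear operator $\beta_j$ on $\sU_0(N)$, and the preceding sentence defines it by a pp formula.

Let $\DD \subseteq \DD_0$ consist of those modules for which $\beta_1, \ldots, \beta_\ell$ satisfy the defining relations of $B$. The image of a noncommutative polynomial in the $\beta_j$ is pp-definable, so this adds finitely many pp-pairs to the axioms. Letting $b_j$ act as $\beta_j$ on $I(N) = \sU_0(N)$, we obtain an interpretation functor $I\colon \DD \to \Mod B$. As $I(N)$ is a subquotient of a finite power of $N$, it preserves finite-dimensionality.

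Finally, let $N = G(X)$. By proposition \ref{proposition:RecoverGliders}, the space $\sV(N)$ with its subspaces $\sU_i(N)$ is naturally isomorphic to $\sigma(X)^m = \sigma(X^m)$. So $N \in \DD_0$. For $\xi \in X^m$ and $v = (\xi,0)$, we find $u = (0,b_j\xi)$ and $v' = (b_j\xi,0)$. Hence, $N \in \DD$ and $I(N) \cong X^m$.
\end{proof}

\begin{corollary}\label{corollary:Faithful}
Let $\delta$ be a sentence axiomatizing $\DD$. A sentence $\chi$ holds in all $B$-modules if and only if $\delta \to \chi^I$ holds in all $A$-modules. The same is true for finite-dimensional modules.
\end{corollary}

\begin{proof}
If $\chi$ holds in all $B$-modules, then it holds in $I(N)$ for each $N \in \DD$. Conversely, if $\delta \to \chi^I$ holds in $G(X)$, then $\chi$ holds in $X^m$, and thus in $X$ by remark \ref{remark:BaurMonk}. The argument restricts to finite-dimensional modules since $G$ and $I$ preserve them.
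\end{proof}

\subsection{The word problem}

Decidability is usually discussed for algebras that are given recursively. The formulation below does not need this assumption, and it implies theorem \ref{theorem:IntroUndecidable} whenever the assumption holds.

\begin{theorem}\label{theorem:Undecidable}
There is a finite subset $A_0 \subseteq A$ such that, among the sentences using only scalars from $A_0$, neither those valid in all $A$-modules nor those valid in all finite-dimensional $A$-modules form a recursive set.
\end{theorem}

\begin{proof}
Let $\Pi$ be a finitely presented group. We apply theorem \ref{theorem:Interpretation} to $B = k\Pi$, generated by the generators of $\Pi$ and their inverses. Only finitely many elements of $A$ occur in $\delta$ and in the formulas defining $I$. For a word $w$ in the generators of $B$, let $\chi_w$ be the sentence $\forall v\,(wv = v)$. The sentence $\delta \to \chi_w^I$ can be computed from $w$, and it uses no further scalars.

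By corollary \ref{corollary:Faithful}, this sentence holds in all $A$-modules if and only if $w$ acts trivially on every $k\Pi$-module, that is, if and only if $w=1$ in $\Pi$. By the Novikov--Boone theorem (see \cite[chapter 12]{Rotman95}), there is a $\Pi$ for which this is undecidable.

Likewise, $\delta \to \chi_w^I$ holds in all finite-dimensional $A$-modules if and only if $w$ acts trivially on every finite-dimensional $k\Pi$-module. Finitely generated linear groups are residually finite by Malcev's theorem, and a finite group acts faithfully on its regular representation. So the condition says that $w$ is trivial in every finite quotient of $\Pi$. By a theorem of Slobodskoi (\cite{Slobodskoi81}, see also \cite{BridsonWilton15}), there is a finitely presented $\Pi$ for which this is undecidable.

We take for $A_0$ the set of scalars needed for these two groups.
\end{proof}

\begin{corollary}
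A finite-dimensional algebra over an algebraically closed field whose theory of modules is decidable has finite or tame representation type.
\end{corollary}

\begin{proof}
By Drozd's theorem \cite{CrawleyBoevey88, Drozd80}, any other algebra is wild.
\end{proof}

\appendix

\section{Comparison to earlier works}

We indicate here which ingredients come from the literature, and how our statements differ from the earlier ones.

\subsubsection*{Strictly wild and controlled wild algebras}
For a strictly wild algebra, the embedding $F$ can be chosen to be full. For a finitely controlled wild algebra, it can be chosen so that $\Hom_A(FX,FY)$ is the direct sum of $F\Hom(X,Y)$ and a space of radical maps, namely those which factor through sums of copies of one fixed finite-dimensional module. Interpretations were constructed under these hypotheses in \cite{Prest96a} and \cite{GregoryPrest16}, respectively, and the latter paper is the closest predecessor of this one.

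Ringel asked whether every wild algebra is controlled wild (see \cite{Han01} for this notion). A positive answer has been announced by Drozd, but we know of no published proof. Our argument is independent of this question: proposition \ref{proposition:T} applies to all morphisms between modules $F(X)$ without describing them.

\subsubsection*{General representation embeddings}
An arbitrary representation embedding was known to induce an embedding of Ziegler spectra \cite{Prest96b} and an embedding of lattices of pp formulas \cite{GregoryPrest16}. These results give lower bounds for several model-theoretic dimensions, but they do not provide an interpretation.

\subsubsection*{The bimodule $E$}
The bimodule $M^* \otimes_A M$ underlies the comatrix coring of $M$ \cite{ElKaoutitGomez03}. Corings also occur, as bocses, in the proof of the tame--wild dichotomy \cite{CrawleyBoevey88}. We use neither the comultiplication nor the reduction algorithm for bocses. The dimension count in lemma \ref{lemma:NonzeroTorsion} is the usual proof of a special case of Miyata's splitting theorem \cite{Miyata67}.

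\subsubsection*{Gliders}
From \cite{HenrardVanRoosmalen20} we take the language of gliders, and our argument resembles that paper in keeping a filtration at selected degrees while allowing the module that carries it to change. Our proofs do not rely on the theorems of that paper. The functor $\rho$ is a rescaled quotient by a Rees module, and the proof of theorem \ref{theorem:GliderSurvives} is close in spirit to the interleaving arguments of multiparameter persistence (see \cite{Lesnick15}).

\subsubsection*{What is not proved}
We do not know whether one can always take $m=1$ in theorem \ref{theorem:Interpretation}. By remark \ref{remark:BaurMonk}, this makes no difference for first-order theories. We also do not address the other half of Prest's conjecture, which predicts that tame algebras have a decidable theory of modules (see \cite{Gregory21} for the case of tubular algebras).

\end{document}
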